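\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=3cm]{geometry}

\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}\nolimits}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\tp}{\operatorname{tp}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\acleq}{\operatorname{acl}^{\operatorname{eq}}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Cb}{\operatorname{Cb}}
\newcommand{\base}{\operatorname{base}}
\newcommand{\Aut}{\operatorname{Aut}}
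\newcommand{\Th}{\operatorname{Th}}
\newcommand{\cU}{\mathbb{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{Forking and equations in categorical stable theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a strongly minimal theory which is not equational. Hence finite Morley rank does not imply equationality, and equationality cannot be tested on formulas in one variable. We also construct a stable $\omega$-categorical theory which is neither equational nor CM-trivial. Both examples are obtained from a single predimension on coloured geometries of points, lines and planes.
\end{abstract}

\maketitle

\section{Introduction}

A formula $\varphi(x,y)$ is an \emph{equation} if the finite intersections of its instances satisfy the descending chain condition, and a theory is \emph{equational} if every formula is a Boolean combination of equations. These notions are due to Srour, see \cite{PS,Ju,JL}, and \cite{CM} for a generalization to NIP theories. Equational theories are stable, and equations play the role in them that Zariski closed sets play for forking in algebraically closed fields. Few stable theories are known to be non-equational. There are the coloured pseudospaces of Hrushovski and Srour \cite{HS} and of Martin-Pizarro and Ziegler \cite{MPZ21}, and there are free groups and free products \cite{Se,MS}. None of these has finite rank, and none is $\omega$-categorical.

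Strong finiteness assumptions often make \emph{forking} tame. An $\omega$-categorical $\omega$-stable theory is one-based \cite{CHL}, hence equational and CM-trivial. In monadically stable theories forking is trivial in a very strong sense \cite{BS}. Chernikov \cite{Ch} and Laskowski \cite{La} recently extended this, over arbitrary sets, to monadically NIP theories, which are the dp-minimal theories with endless indiscernible triviality \cite{BL}. On the other hand, \cite{Ch} gives an unstable example showing that $\omega$-categoricity does not guarantee the existence of non-forking extensions over any finite set. Here we ask how tame forking has to be under minimality or $\omega$-categoricity alone, when no triviality is assumed. We show that the weak forms of tameness mentioned above can fail even for stable theories.

Our first result is that \emph{there is a strongly minimal theory which is not equational} (Theorem~\ref{thm:sm}). To our knowledge, it was open whether every theory of finite Morley rank is equational. It was also unknown whether equationality follows from the case of formulas $\varphi(x,y)$ with $x$ a single variable (see \cite{Ju,MPZ20}), as stability and NIP do. The example shows that it does not (Corollary~\ref{cor:onevar}).

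Our second result is that \emph{there is a stable $\omega$-categorical theory which is neither CM-trivial nor equational} (Theorem~\ref{thm:omega}). As far as we know, either failure is new in the $\omega$-categorical setting. Hrushovski's stable $\omega$-categorical pseudoplane \cite{Hr88,Wa} is not one-based, but it is CM-trivial. The stable theories which fail CM-triviality in \cite{BP,Ev03,MT} are not $\omega$-categorical.

The proofs combine several earlier ideas. As in \cite{HS}, lines and incident point--plane pairs have colours, which agree except on a sparse set of flags. As in the work of M\"uller and Tent \cite{MT}, who constructed almost strongly minimal geometries that are $2$-ample but not $3$-ample, the predimension has a positive term counting flags, and is submodular only on suitable sets. The control function in Section~\ref{sec:omega} follows \cite{Hr88}, and the collapse in Section~\ref{sec:sm} follows \cite{Hr93}. The main new ingredient is Proposition~\ref{prop:key}, which bounds the error caused by the flag term linearly in the number of new incidences. If incidences are given a very large weight, this yields submodularity with room to spare. That room allows us to colour the flags, to vary the weight of the vertices over an interval, and to use a control function.

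We do not obtain $n$-ample $\omega$-categorical stable theories for $n\geq 3$. Our method does not seem to extend directly to longer flags.

\section{Preliminaries}

We write $\cU$ for a monster model of a complete theory $T$, and $\ind$ for non-forking independence. Our reference for stability theory is \cite{Pi96}.

\subsection{Equations}

We use the following form of the definition, which is equivalent to the chain condition by compactness.

\begin{definition}
A formula $\varphi(x,y)$ is an \emph{equation} if there is no sequence $(a_n,b_n)_{n<\omega}$ in $\cU$ such that $\models\varphi(a_n,b_m)$ for all $n<m$ and $\models\neg\varphi(a_n,b_n)$ for all $n$. The theory $T$ is \emph{equational} if every formula $\varphi(x,y)$, with $x,y$ finite tuples of variables, is equivalent to a Boolean combination of equations $\psi(x,y)$.
\end{definition}

See \cite{Ju} for the equivalence of this with other versions of the definition. We will rule out equations with parameters as well.

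\subsection{Forking and CM-triviality}

\begin{fact}[see \cite{Pi96}]\label{fact:stat}
Let $T$ be stable. A global $A$-invariant type does not fork over $A$, and any two global non-forking extensions of a complete type over $A$ are conjugate under $\Aut(\cU/A)$. In particular, a complete type over $A$ with a global $A$-invariant extension is stationary.
\end{fact}

\begin{definition}[\cite{Hr93,Pi00,Ev03}]\label{def:ample}
Let $T$ be stable.
\begin{enumerate}
\item $T$ is \emph{CM-trivial} if, whenever $A\subseteq B$ are algebraically closed in $\cU^{\operatorname{eq}}$ and $\acleq(cA)\cap B=A$, we have $\Cb(c/A)\subseteq\acleq(\Cb(c/B))$.
\item A triple $(a,b,c)$ is \emph{$2$-ample} if $\tp(c/a)$ forks over $\emptyset$, $c\ind_b a$, and
\[
\acleq(a)\cap\acleq(b)=\acleq(\emptyset),\qquad \acleq(ab)\cap\acleq(ac)=\acleq(a).
\]
\end{enumerate}
\end{definition}

\begin{remark}\label{rem:ample}
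If there is a $2$-ample triple, then $T$ is not CM-trivial. Otherwise, taking $A=\acleq(a)$ and $B=\acleq(ab)$, we would get $\Cb(c/A)\subseteq\acleq(a)\cap\acleq(b)=\acleq(\emptyset)$, so $c\ind a$.
\end{remark}

\section{A predimension with a flag term}

\subsection{Spaces and tight sets}

Our language consists of unary predicates $P,Q,L_0,L_1,U$ and binary relations $E,R_0,R_1,H$. In all our structures the unary predicates partition the universe and the binary relations are symmetric. Elements of $P$, $Q$, $L_i$ and $U$ are called \emph{points}, \emph{planes}, \emph{lines of colour $i$} and \emph{markers}, respectively. Markers are needed only in Section~\ref{sec:sm}.

An \emph{edge} is an unordered pair in $E$. The words \emph{neighbour} and \emph{adjacent} always refer to $E$. A \emph{link of colour $i$} is an unordered pair in $R_i$. A \emph{flag} is a triple $(p,l,q)$ of a point, a line and a plane such that $l$ is adjacent to $p$ and $q$. We call $p$ and $q$ its \emph{ends}.

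Let $v(x)=1$ for points and planes, $v(x)=3$ for lines, and $v(x)=0$ for markers. For a finite set $X$, let $v(X)=\sum_{x\in X}v(x)$, and let $e(X)$ be the number of edges in $X$.

\begin{definition}
A \emph{space} is a structure satisfying the following.
\begin{enumerate}
\item[(S1)] Every edge joins a line to a point or a plane. Every link joins a point to a plane, and has only one colour. Every $H$-pair joins a marker to a non-marker.
\item[(S2)] The ends of every flag form a link.
\item[(S3)] $3e(X)\leq 4v(X)$ for every finite subset $X$.
\end{enumerate}
A flag is \emph{matched} if its line has the same colour as the link between its ends.
\end{definition}

Fix $N=10^6$ and a real number $\theta$ with $1.1N\leq\theta\leq1.2N$. For a finite set $X$, let $h(X)$, $r(X)$ and $t(X)$ be the numbers of $H$-pairs, links and matched flags contained in $X$. We define
\begin{gather*}
w(X)=\theta v(X)+|X\cap U|,\\
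\delta(X)=w(X)-Ne(X)-h(X)-r(X)+t(X).
\end{gather*}

\begin{definition}
A subset $A$ of a structure $B$ is \emph{tight} in $B$ if every $x\in B\setminus A$ has at most $v(x)$ neighbours in $A$.
\end{definition}

Intersections of tight sets are tight, and a tight subset of a tight subset is tight. We write $\gen X$ for the least tight set containing $X$. In a finite space it is obtained from $X$ by repeatedly adding an element $x$ with at least $v(x)+1$ neighbours in the current set. Such an $x$ is not a marker, and $\theta v(x)\leq 0.9N(v(x)+1)$. So, if $k=e(\gen X)-e(X)$, then
\begin{equation}\label{eq:closure}
w(\gen X\setminus X)\leq 0.9Nk\quad\text{and}\quad|\gen X\setminus X|\leq k/2.
\end{equation}

\begin{definition}
Let $B,C$ be spaces whose intersection is a common substructure $A$, tight in both. The \emph{free amalgam} $B\oplus_AC$ is the union of $B$ and $C$ with only the following relations added. A point and a plane, one in $B\setminus A$ and the other in $C\setminus A$, get a link of colour $i$ if some line of colour $i$ in $A$ is adjacent to both.
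\end{definition}

\begin{remark}\label{rem:free}
Let $D=B\oplus_AC$ be finite.
\begin{enumerate}
\item A point or plane outside $A$ has at most one neighbour in $A$. Hence $D$ satisfies (S1) and (S2). The flags contained in neither $B$ nor $C$ are all matched, and correspond bijectively to the added links. So $\delta(D)=\delta(B)+\delta(C)-\delta(A)$.
\item Both $B$ and $C$ are tight in $D$. The map $S\mapsto S\cap C$ is a bijection from the tight sets between $B$ and $D$ to the tight sets between $A$ and $C$. For such $S$ we have $\delta(S)-\delta(B)=\delta(S\cap C)-\delta(A)$.
\item If $B$ is tight in $B'$ and $B'\cap C=A$, then $B'\oplus_AC=B'\oplus_BD$.
\end{enumerate}
\end{remark}

\subsection{Submodularity}

We first note a consequence of (S3). Suppose that $k$ points and planes outside a finite set $W$ have at least two neighbours in $W$ each. Then $6k\leq 4(k+3|W|)$, so
\begin{equation}\label{eq:two}
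k\leq 6|W|.
\end{equation}
In particular, two distinct lines have at most $12$ common neighbours. Call a flag \emph{shared} in a space $X$ if another flag of $X$ has the same ends.

\begin{lemma}\label{lem:shared}
A finite space $X$ has at most $1056|X|$ shared flags.
\end{lemma}

\begin{proof}
By (S3), $e(Y)\leq4|Y|$ for all $Y\subseteq X$. By repeatedly removing a vertex of least degree, we can orient the edges so that all out-degrees are at most $8$. Call a flag \emph{inward} if both of its edges point to its line.

A flag that is not inward is determined by one of its edges and an out-neighbour of its line. So there are at most $8e(X)\leq32|X|$ such flags. At most $8$ inward flags have any given ends. So at most $256|X|$ inward flags have the same ends as a flag that is not inward.

For any other shared flag $(p,l,q)$, there is $l'\neq l$ such that $(p,l,q)$ and $(p,l',q)$ are both inward. There are at most $64|X|$ choices for $(p,l,l')$, and then at most $12$ for $q$. The total is at most $(32+256+768)|X|$.
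\end{proof}

\begin{proposition}\label{prop:key}
Let $A,B$ be tight in a finite space $Z$. Call a pair or a flag of $Z$ \emph{new} if it is contained in neither $A$ nor $B$. Let $m,h',r',t'$ be the numbers of new edges, new $H$-pairs, new links and new matched flags. Then $t'-r'\leq0.03Nm$, and hence
\begin{equation}\label{eq:key}
\delta(Z)+\delta(A\cap B)-\delta(A)-\delta(B)\leq w(Z\setminus(A\cup B))-0.97Nm-h'.
\end{equation}
\end{proposition}

\begin{proof}
The left side of \eqref{eq:key} equals $w(Z\setminus(A\cup B))-Nm-h'-r'+t'$. So it suffices to show that there are at most $r'+30000m$ new flags. We divide them into three groups.

(i) \emph{New flags with both ends in $A$, or both ends in $B$.} Suppose the ends are in $A$. Then the line $l$ is outside $A$. As the flag is not contained in $B$, one of its edges is new. The flag is determined by that edge and one of the at most $3$ neighbours of $l$ in $A$. The same holds with $A$ and $B$ interchanged, so this group has at most $6m$ flags.

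(ii) \emph{Flags whose ends form a new pair, and which are not shared in $Z$.} By (S2) there are at most $r'$ of these.

(iii) \emph{Flags whose ends form a new pair, and which are shared in $Z$.} Let $W_0$ be the set of endpoints of new edges. Obtain $W_1$ from $W_0$ by adding, for each point or plane in $W_0\setminus B$, its unique neighbour in $B$ if it has one. Obtain $W_2$ from $W_1$ by adding all points and planes with at least two neighbours in $W_1$. Then $|W_1|\leq4m$, and $|W_2|\leq28m$ by \eqref{eq:two}.

Let $\{x,y\}$ be a new pair consisting of a point and a plane, both adjacent to distinct lines $l,l'$. We claim that $x,y,l,l'\in W_2$.

Suppose one of $x,y$, say $y$, lies outside $A\cup B$. Then all edges at $y$ are new, so $y,l,l'\in W_0$, and thus $x\in W_2$. Otherwise we may assume that $x\in A\setminus B$ and $y\in B\setminus A$. As $y$ has at most one neighbour in $A$, one of $l,l'$ lies outside $A$. Its edge to $x$ is new, so $x\in W_0$. Symmetrically $y\in W_0$. If $l\notin A\cap B$, then one of its edges to $x,y$ is new, so $l\in W_0$. If $l\in A\cap B$, then $l$ is the neighbour of $x$ in $B$, so $l\in W_1$. The same applies to $l'$, proving the claim.

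Thus every flag in this group is shared in $W_2$. By Lemma~\ref{lem:shared}, there are at most $1056\cdot28m=29568m$ of them.
\end{proof}

For tight subsets $A,B$ of a finite space, we define their \emph{defect} as
\[
\Delta(A,B)=\delta(A)+\delta(B)-\delta(A\cap B)-\delta(\gen{A\cup B}).
\]

\begin{cor}\label{cor:submod}
Let $m$ be the number of edges of $\gen{A\cup B}$ contained in neither $A$ nor $B$. Then $\Delta(A,B)\geq0.07Nm$. Moreover, either $\Delta(A,B)\geq1$, or else $\Delta(A,B)=0$ and $\gen{A\cup B}=A\oplus_{A\cap B}B$.
\end{cor}

\begin{proof}
The first statement follows from \eqref{eq:closure} and \eqref{eq:key}. For the second, we may assume $m=0$. Then $\gen{A\cup B}=A\cup B$ and $\Delta(A,B)=h'+r'-t'$. Every new flag has its line in $A\cap B$, one end in $A\setminus B$ and the other in $B\setminus A$. By tightness, it is determined by its ends. So $\Delta(A,B)$ is the number of new $H$-pairs plus the number of new links which do not join the ends of a matched flag. If it is $0$, then by (S2) the space $A\cup B$ is the free amalgam.
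\end{proof}

We write $e(X/A)=e(A\cup X)-e(A)$, and similarly $h(X/A)$.

\begin{cor}\label{cor:rel}
Let $A$ be tight in a finite space $B$, let $X\subseteq B\setminus A$, and let $Z=\gen{A\cup X}$. Then
\[
\delta(Z)-\delta(A)\leq w(X)-0.97Ne(X/A)-h(X/A)-|Z\setminus(A\cup X)|.
\]
\end{cor}

\begin{proof}
Apply \eqref{eq:key} with both tight sets equal to $A$, and apply \eqref{eq:closure} to $A\cup X$.
\end{proof}

\subsection{Closed sets and generic structures}

\begin{definition}
A finite subset $A$ of a space $B$ is \emph{closed} in $B$, written $A\leq B$, if $A$ is tight and $\delta(A)\leq\delta(S)$ for every finite tight $S$ with $A\subseteq S\subseteq B$. We write $A\ll B$ if moreover the inequality is strict whenever $S\neq A$.
\end{definition}

\begin{lemma}\label{lem:closed}
Let $B,C$ be finite spaces.
\begin{enumerate}
\item If $A\leq B$ and $S$ is tight in $B$, then $A\cap S\leq S$. The relation $\leq$ is transitive, and intersections of closed subsets of $B$ are closed.
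\item If $A\leq B$, $X\subseteq B\setminus A$ and $Z=\gen{A\cup X}$, then
\[
3e(X/A)\leq4v(X),\qquad\delta(Z)-\delta(A)\leq3\theta|X|,\qquad|Z\setminus A|\leq4\theta|X|.
\]
\item If $A\leq C$ and $A=B\cap C$ is tight in $B$, then $B\oplus_AC$ is a space and $B\leq B\oplus_AC$. If in addition $A\subseteq B_0\leq B$, then $B_0\oplus_AC\leq B\oplus_AC$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $S'$ be tight with $A\cap S\subseteq S'\subseteq S$. By Corollary~\ref{cor:submod},
\[
\delta(S')-\delta(A\cap S)\geq\delta(\gen{A\cup S'})-\delta(A)\geq0.
\]
If $A\leq B\leq C$ and $S\supseteq A$ is tight in $C$, it follows that $\delta(S)\geq\delta(S\cap B)\geq\delta(A)$. If $A,A'\leq B$, then $A\cap A'\leq A'\leq B$.

(2) All three bounds follow from Corollary~\ref{cor:rel}, since $\delta(Z)\geq\delta(A)$ and $w(X)\leq3\theta|X|$. For the first, remove the markers from $X$ and use $1.2/0.97<4/3$.

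(3) For $X\subseteq B\oplus_AC$ we have $e(X)\leq e(X\cap B)+e((X\setminus B)/A)$. So (S3) follows from (2). Remark~\ref{rem:free}(2) gives $B\leq B\oplus_AC$. The last statement follows by applying this to $B\oplus_{B_0}(B_0\oplus_AC)$.
\end{proof}

Suppose that every finite subset of a space $M$ lies in a closed set. Then every finite $X\subseteq M$ lies in a least closed set $\cl(X)$, and we put $d(X)=\delta(\cl(X))$. We have
\begin{equation}\label{eq:d}
d(X)=\min\{\delta(S):X\subseteq S,\ S\text{ finite and tight}\}.
\end{equation}
Indeed, given such an $S$, take a closed $B\supseteq S$, and a tight $A$ between $S$ and $B$ with $\delta(A)$ least. Then $A$ is closed, so $d(X)\leq\delta(A)\leq\delta(S)$.

\begin{definition}
An \emph{amalgamation class} is a class $\K$ of finite spaces, closed under isomorphisms and tight substructures, with the following properties. The empty set is closed in every member of $\K$. If $B,C\in\K$, $A\leq B$ and $A\leq C$, then $B$ and $C$ embed over $A$ onto closed subsets of a common member of $\K$.

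A space $M$ is \emph{$\K$-rich} if every finite subset of $M$ lies in a closed set belonging to $\K$, and whenever $A\leq M$ and $A\leq B\in\K$, the space $B$ embeds over $A$ onto a closed subset of $M$.
\end{definition}

\begin{fact}[Fra\"iss\'e's construction, see \cite{Hr93,Wa}]\label{fact:generic}
For every amalgamation class $\K$ there is a countable $\K$-rich space. The isomorphisms between closed subsets of two $\K$-rich spaces form a back-and-forth system, so they are elementary.
\end{fact}

\section{Forking in the generic structures}\label{sec:forking}

In this section $\K$ is an amalgamation class and $T$ is a complete theory such that:
\begin{enumerate}
\item[(G1)] $T$ is stable and $\cU$ is $\K$-rich;
\item[(G2)] if $B,C\in\K$, $A\leq B$ and $A\ll C$, then $B\oplus_AC\in\K$;
\item[(G3)] $\K$ contains the four spaces which consist of a single flag.
\end{enumerate}

\begin{lemma}\label{lem:indep}
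Let $A\ll C\leq\cU$. Then $\tp(C/A)$ is stationary. Its non-forking extension to a closed set $B\supseteq A$ is the type of any copy $C'$ of $C$ over $A$ such that $B\cup C'$ is closed and equals $B\oplus_AC'$.
\end{lemma}

\begin{proof}
Such a copy exists by (G1) and (G2), and its type over $B$ is unique by Fact~\ref{fact:generic}. By Lemma~\ref{lem:closed}(3), these types are compatible as $B$ grows. Their union is a global $A$-invariant extension of $\tp(C/A)$, so Fact~\ref{fact:stat} applies.
\end{proof}

\begin{remark}\label{rem:small}
\begin{enumerate}
\item In a space consisting of a single flag $(p,l,q)$ all subsets are tight, and
\begin{gather*}
\delta(p)=\delta(q)=\theta,\quad\delta(l)=3\theta,\quad\delta(pq)=2\theta-1,\\
\delta(pl)=\delta(lq)=4\theta-N,\quad\delta(plq)\geq5\theta-2N-1.
\end{gather*}
So $A\ll C$ whenever $A\subseteq C\subseteq\{p,l,q\}$.
\item If a space consists of a line $l$ and a set $X$ of at most three points and planes, then $X$ is closed in it, since $\delta(Xl)-\delta(X)\geq3\theta-3N>0$.
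\end{enumerate}
\end{remark}

\subsection{Ampleness}

\begin{proposition}\label{prop:ample}
Every closed matched flag $(p,l,q)$ in $\cU$ is $2$-ample. In particular, $T$ is not CM-trivial.
\end{proposition}

\begin{proof}
We use Lemma~\ref{lem:indep} and Remark~\ref{rem:small} throughout. The flag equals $\{p,l\}\oplus_{\{l\}}\{l,q\}$, so $q\ind_lp$. Since $p$ and $q$ are linked, $\tp(q/p)$ forks over $\emptyset$.

Let $p'$ realize the non-forking extension of $\tp(p/l)$ to $\{p,l\}$. Then $\{p,p',l\}$ is closed, hence so is $\{p,p'\}$, and therefore $p\ind p'$. By stationarity, $p$ and $p'$ have the same type over $\acleq(l)$. So
\[
\acleq(p)\cap\acleq(l)\subseteq\acleq(p)\cap\acleq(p')=\acleq(\emptyset).
\]

Let $q'$ realize the non-forking extension of $\tp(q/pl)$ to $\{p,l,q\}$. Then $\{p,l,q,q'\}$ is closed, hence so is $\{p,q,q'\}=\{p,q\}\oplus_{\{p\}}\{p,q'\}$. Therefore $q\ind_pq'$. As $q$ and $q'$ have the same type over $\acleq(pl)$, we get
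\[
\acleq(pl)\cap\acleq(pq)\subseteq\acleq(pq')\cap\acleq(pq)=\acleq(p).
\]
Closed matched flags exist by (G1) and (G3), so we conclude by Remark~\ref{rem:ample}.
\end{proof}

\subsection{Failure of equationality}

Fix a closed set $B$ of parameters. For $i\in\{0,1\}$, let $s_i(x,y)$ be the type over $B$ of a point $p$ and a plane $q$ with a link of colour $i$, such that $B\cup\{p,q\}$ is closed and equals $B\oplus_\emptyset\{p,q\}$.

\begin{proposition}\label{prop:noneq}
For each $i\in\{0,1\}$ there is a sequence $(p_n,q_n)_{n<\omega}$ such that $(p_n,q_m)\models s_i$ for all $n\neq m$ and $(p_n,q_n)\models s_{1-i}$ for all $n$. Consequently, $R_0(x,y)$ is not a Boolean combination of equations, even with parameters.
\end{proposition}

\begin{proof}
Fix $k<\omega$. Let $F_n=(p_n,l,q_n)$, for $n<k$, be flags with a common line $l$ of colour $i$, whose links have colour $1-i$. Let $\Sigma$ be their free amalgam over $\{l\}$. By (G2), (G3) and Remark~\ref{rem:small}(1), we have $B\oplus_\emptyset\Sigma\in\K$. So we may assume that this space is closed in $\cU$.

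Now $\{p_n,q_n\}\leq F_n\leq\Sigma$. For $n\neq m$, the flag $(p_n,l,q_m)$ is matched, by the definition of the free amalgam. By Lemma~\ref{lem:closed}(3),
\[
\{p_n,q_m\}\leq\{p_n,l\}\oplus_{\{l\}}\{l,q_m\}\leq F_n\oplus_{\{l\}}F_m\leq\Sigma.
\]
By the same lemma, $B\oplus_\emptyset\{p_n,q_m\}$ is closed in $\cU$ for all $n,m<k$. So the pairs have the required types, and compactness gives an infinite sequence.

It follows that every equation over $B$ which belongs to $s_i$ also belongs to $s_{1-i}$. Thus $s_0$ and $s_1$ contain the same equations over $B$, while they disagree on $R_0(x,y)$. Finally, every finite set of parameters lies in some closed set $B$.
\end{proof}

\section{A stable $\omega$-categorical theory which is not CM-trivial}\label{sec:omega}

In this section spaces have no markers, and $\theta$ is irrational. Let $g(n)$ be the least of the fractional parts of $\theta,2\theta,\dots,3n\theta$, and let
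\[
f(n)=\sum_{j=1}^n\frac{g(j)}{2j}.
\]
The function $g$ is positive and non-increasing, so $f(2n)\leq f(n)+g(n)/2$.

\begin{lemma}
There is an irrational $\theta\in(1.1N,1.2N)$ for which $f$ is unbounded.
\end{lemma}

\begin{proof}
For each $k$, the set of $\theta$ with $\sup f>k$ is open in the irrationals. It is also dense. Indeed, given a rational $a/b$ with $b>0$ and any $n$, every irrational $\theta$ sufficiently close to $a/b$ from below satisfies $g(n)\geq1/(2b)$. Then $f(n)\geq\frac1{4b}\sum_{j\leq n}\frac1j$, which exceeds $k$ for large $n$. We conclude by the Baire category theorem.
\end{proof}

Fix such a $\theta$. Let $\K_f$ be the class of finite spaces in which every tight subset $S$ satisfies $\delta(S)\geq f(|S|)$.

\subsection{Amalgamation}

\begin{lemma}\label{lem:fam}
If $B_1,B_2\in\K_f$, $A\leq B_1$ and $A\leq B_2$, then $B_1\oplus_AB_2\in\K_f$.
\end{lemma}

\begin{proof}
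The amalgam is a space by Lemma~\ref{lem:closed}(3). Let $S$ be tight in it, and put $S_i=S\cap B_i$ and $S_0=S\cap A$. By symmetry, assume $|S_1|\leq|S_2|=n$. We may also assume $S_1\neq S_0$, as otherwise $S=S_2$.

Let $\eta=\delta(S_1)-\delta(S_0)$, and let $m$ be the number of edges between $S_1\setminus A$ and $A\setminus S$. Since $A\leq B_1$, Corollary~\ref{cor:submod} gives $\eta\geq\Delta(S_1,A)\geq0.07Nm$. Moreover, $\eta$ is non-negative and differs by an integer from $j\theta$ for some $1\leq j\leq3n$. So $\eta\geq g(n)$.

We have $\delta(S)=\delta(S_2)+\eta-k$, where $k$ counts the links between $S_1\setminus A$ and $S_2\setminus A$ which were added on account of a line $l\in A\setminus S$. Such a link is determined by an edge from $S_1\setminus A$ to $l$ and one of the at most $3$ neighbours of $l$ in $S$. So $k\leq3m\leq\eta/2$, and
\[
\delta(S)\geq f(n)+g(n)/2\geq f(2n)\geq f(|S|).\qedhere
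\]
\end{proof}

So $\K_f$ is an amalgamation class satisfying (G2). It satisfies (G3) because $f(3)<1$. Let $M_f$ be the countable $\K_f$-rich space, and let $T_f=\Th(M_f)$.

\begin{lemma}\label{lem:cat}
The theory $T_f$ is $\omega$-categorical, and all of its models are $\K_f$-rich.
\end{lemma}

\begin{proof}
For finite $X\subseteq M_f$, Lemma~\ref{lem:closed}(2) and \eqref{eq:d} give
\[
f(|\cl(X)|)\leq d(X)\leq\delta(\gen X)\leq3\theta|X|.
\]
As $f$ is increasing and unbounded, $|\cl(X)|$ is bounded in terms of $|X|$. The language is finite, so by Fact~\ref{fact:generic} there are finitely many $n$-types for each $n$. In particular, the property of being a closed set of a given size is definable, so richness passes to all models.
\end{proof}

\subsection{Stability}

For finite $X,A\subseteq\cU\models T_f$, let $d(X/A)=d(X\cup A)-d(A)$. This is non-negative. It is also non-increasing in $A$: for closed $A\subseteq B$, Corollary~\ref{cor:submod} and \eqref{eq:d} give
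\[
d(X\cup B)\leq d(X\cup A)+\delta(B)-\delta(\cl(X\cup A)\cap B)\leq d(X\cup A)+d(B)-d(A).
\]
For infinite $X$, let $\cl(X)$ be the union of the closures of the finite subsets of $X$. Note that $\cl(X)\subseteq\acl(X)$.

\begin{lemma}\label{lem:stable}
The theory $T_f$ is stable.
\end{lemma}

\begin{proof}
Let $M\prec\cU$, and let $a$ be a finite tuple. Let $\rho$ be the infimum of $d(a/A')$ over finite $A'\subseteq M$. Choose a countable $A\subseteq M$ such that the infimum over finite subsets of $A$ is also $\rho$. Enlarging $A$ in $\omega$ steps, we may assume that $C=\cl(aA)$ satisfies $C\cap M=A$. We claim that $\cl(C\cup M)=C\cup M=C\oplus_AM$.

Let $X\subseteq C\cup M$ be finite, and let $Y=\cl(X)$. If $Y'$ is tight and $X\subseteq Y'\subsetneq Y$, then $\delta(Y')>\delta(Y)$, by \eqref{eq:d} and the irrationality of $\theta$. Choose $\varepsilon\in(0,1)$ smaller than all these differences. Choose a closed $A'\subseteq A$ such that $d(a/A')<\rho+\varepsilon$ and $C'=\cl(aA')$ contains $X\cap C$. Choose a closed $B'\subseteq M$ containing $A'\cup(X\cap M)$, and put $V=\gen{C'\cup B'}$. Since $\delta(C'\cap B')\geq\delta(A')$, we have
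\[
\Delta(C',B')+\bigl(\delta(V)-d(V)\bigr)\leq d(a/A')-d(a/B')<\varepsilon.
\]
Both summands are non-negative. By Corollary~\ref{cor:submod}, $V$ is the free amalgam of $C'$ and $B'$ over $C'\cap B'\subseteq A$. By the same corollary,
\[
\delta(Y\cap V)-\delta(Y)\leq\delta(V)-\delta(\gen{Y\cup V})\leq\delta(V)-d(V)<\varepsilon.
\]
So $Y\subseteq V\subseteq C\cup M$, by the choice of $\varepsilon$. As $X$ was arbitrary, the claim follows.

By the claim, a finite subset of $C\cup M$ is closed in $C\cup M$ exactly when it is closed in $\cU$. So, by Fact~\ref{fact:generic}, $\tp(a/M)$ is determined by $A$ and the isomorphism type of the countable structure $(C,a)$ over $A$. Hence there are at most $|M|^{\aleph_0}$ types over $M$.
\end{proof}

\begin{theorem}\label{thm:omega}
The theory $T_f$ is stable and $\omega$-categorical, and it is neither CM-trivial nor equational.
\end{theorem}

\begin{proof}
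Lemmas~\ref{lem:cat} and~\ref{lem:stable} give $\omega$-categoricity and (G1). Conditions (G2) and (G3) were checked above. So Propositions~\ref{prop:ample} and~\ref{prop:noneq} apply.
\end{proof}

\section{A strongly minimal theory which is not equational}\label{sec:sm}

In this section we allow markers, and we take $\theta=1.1N$, so that $\delta$ is integer-valued. Let $\K_0$ be the class of finite spaces in which $\emptyset$ is closed. By Lemma~\ref{lem:closed}(2), in a member of $\K_0$ both $|\gen X|$ and $\delta(\gen X)$ are bounded in terms of $|X|$.

\subsection{Codes and bunches}

\begin{definition}
Let $A$ be tight in a finite space $B$. We say that $x\in B\setminus A$ is \emph{attached} to $a\in A$ \emph{over $A$} if $\{x,a\}$ is an edge, or an $H$-pair, or a link such that no line of the same colour in $A$ is adjacent to both $x$ and $a$. We let $\base(B/A)$ be the set of $a\in A$ to which some element of $B\setminus A$ is attached over $A$.
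\end{definition}

\begin{remark}\label{rem:base}
Let $F\subseteq A$ be tight, and let $Y=F\cup(B\setminus A)$. Then $B=A\oplus_FY$ if and only if $\base(B/A)\subseteq F$, and in this case $\base(B/A)=\base(Y/F)$. This follows from the definitions, (S2), and the fact that a point or plane outside $A$ has at most one neighbour in $A$.
\end{remark}

\begin{lemma}\label{lem:basesize}
If $A\leq B$, then $|\base(B/A)|$ is bounded in terms of $|B\setminus A|$.
\end{lemma}

\begin{proof}
Let $X=B\setminus A$, and let $A_1$ be the set of neighbours of $X$ in $A$. Then $|A_1|\leq3|X|$. A flag meeting both $X$ and $A\setminus A_1$ has one end $x$ in $X$ and the other in $A\setminus A_1$, and its line is the unique neighbour of $x$ in $A$. So the net contribution to $\delta(B)$ of the pairs and flags which meet $X$ and contain a given $a\in A\setminus A_1$ is minus the number of elements attached to $a$. Therefore
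\[
0\leq\delta(B)-\delta(A)\leq\delta(A_1\cup X)-\delta(A_1)-|\base(B/A)\setminus A_1|.
\]
Finally, $\delta(A_1\cup X)-\delta(A_1)$ is bounded in terms of $|X|$.
\end{proof}

\begin{definition}
A \emph{code} is a pair $(F,Y)$ of finite spaces with $F\subsetneq Y$ such that
\begin{enumerate}
\item $F$ is tight in $Y$ and $F=\gen{\base(Y/F)}$;
\item $\delta(Y)=\delta(F)$, and $\delta(S)>\delta(F)$ for every tight $S$ with $F\subsetneq S\subsetneq Y$.
\end{enumerate}
A \emph{bunch} of type $(F,Y)$ in a space $C$ consists of an embedded copy of $F$, which we also denote by $F$, and tight subsets $Y_1,\dots,Y_n$ of $C$, its \emph{members}. Each member must be isomorphic to $Y$ over $F$, and $Y_i\cap Y_j=F$ for $i\neq j$. A member $Y_j$ is \emph{free} over a tight set $S\supseteq F$ if $Y_j\cap S=F$ and the structure induced on $S\cup Y_j$ is $S\oplus_FY_j$.
\end{definition}

\begin{lemma}\label{lem:count}
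Let $Y_1,\dots,Y_n$ be a bunch over $F$ in a finite space, and let $S\supseteq F$ be tight. Let $S^*=\gen{S\cup Y_1\cup\dots\cup Y_n}$. Then at most $\delta(S)-\delta(S^*)$ members are neither contained in $S$ nor free over $S$.
\end{lemma}

\begin{proof}
Let $S_0=S$ and $S_j=\gen{S_{j-1}\cup Y_j}$. Call the elements of $S_j\setminus(S_{j-1}\cup Y_j)$ \emph{extra}, and let $k_j$ be their number. We have
\[
\delta(S_{j-1})-\delta(S_j)=\bigl(\delta(Y_j\cap S_{j-1})-\delta(F)\bigr)+\Delta(S_{j-1},Y_j).
\]
By the definition of a code, Corollary~\ref{cor:submod} and \eqref{eq:closure}, this is at least $k_j$. It is at least $k_j+1$ if $Y_j$ is neither contained in $S_{j-1}$ nor free over $S_{j-1}$.

Suppose $Y_j$ is neither contained in $S$ nor free over $S$. Then it is not free over $S_{j-1}$. So either it contributes the additional $1$ at step $j$, or $Y_j\subseteq S_{j-1}$. In the latter case $Y_j\setminus F$ contains an extra element. As the sets $Y_j\setminus F$ are disjoint, summing over $j$ gives the result.
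\end{proof}

\begin{lemma}\label{lem:few}
There is a function $\mu_0:\omega\to\omega$ with the following property. If $A\leq C\in\K_0$, and $Y_1,\dots,Y_n$ is a bunch in $C$ over $F\not\subseteq A$, then at most $\mu_0(|F|)$ members satisfy $Y_j\setminus F\subseteq A$.
\end{lemma}

\begin{proof}
Let $B=\gen{A\cup F}$ and $S=\gen{F\cup\base(B/A)}$. By Lemmas~\ref{lem:closed}(2) and~\ref{lem:basesize}, $|S|$ and $\delta(S)$ are bounded in terms of $|F|$. By Lemma~\ref{lem:count}, all but at most $|S|+\delta(S)$ members are free over $S$. So it suffices to show that no member $Y_j$ with $Y_j\setminus F\subseteq A$ is free over $S$.

Suppose that $Y_j$ is such a member. Since $A$ is tight and $F=\gen{\base(Y_j/F)}\not\subseteq A$, some $y\in Y_j\setminus F$ is attached over $F$ to some $x\in F\setminus A$. Now $y\in A\setminus\base(B/A)$, so $x$ is not attached to $y$ over $A$. Hence $\{x,y\}$ is a link, and some line $l\in A$ of the same colour is adjacent to both. Then $l\in\base(B/A)\subseteq S$. By freeness, every neighbour of $y$ in $S$ lies in $F$, so $l\in F$. This contradicts $y$ being attached to $x$ over $F$.
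\end{proof}

\subsection{The collapse}

For a code $(F,Y)$, let
\[
\mu(F,Y)=\mu_0(|F|)+7\theta|F|+|Y|.
\]
A bunch of type $(F,Y)$ is \emph{large} if it has more than $\mu(F,Y)$ members. Let $\K_\mu$ be the class of members of $\K_0$ with no large bunch. It is closed under tight substructures.

\begin{lemma}\label{lem:muam}
Let $B_1,B_2\in\K_\mu$, $A\leq B_1$ and $A\leq B_2$. Suppose that $D=B_1\oplus_AB_2$ is not in $\K_\mu$. Then there are $A\subsetneq A_i\leq B_i$, for $i=1,2$, which are isomorphic over $A$ and satisfy $\delta(A_i)=\delta(A)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:closed}, $B_1,B_2\leq D$ and $D\in\K_0$. So $D$ contains a large bunch $(Y_j)_j$ over some $F$.

Suppose that $F\not\subseteq B_2$, and let $S=\gen{B_1\cup F}$. We show that no member is free over $S$. If $Y_j$ were free, then $Y_j\setminus F\subseteq B_2\setminus A$. As $B_2$ is tight, some $y\in Y_j\setminus F$ is attached over $F$ to some $x\in F\setminus B_2$. By the definition of $D$, the pair $\{x,y\}$ is a link, and a line $l\in A$ of the same colour is adjacent to both. Freeness gives $l\in F$, a contradiction.

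By Lemma~\ref{lem:count} and $B_1\leq D$, all but at most $\delta(S)-\delta(B_1)$ members therefore lie in $S$. If $F\subseteq B_1$, then the whole bunch lies in $B_1$, which is impossible. If $F\not\subseteq B_1$, we count the members using Lemmas~\ref{lem:closed}(2) and~\ref{lem:few}. At most $3\theta|F|$ of them are not contained in $S$. For at most $4\theta|F|$ of them, $Y_j\setminus F$ meets $S\setminus B_1$. For at most $\mu_0(|F|)$ of them, $Y_j\setminus F\subseteq B_1$. So the bunch is not large, a contradiction.

Thus $F\subseteq B_2$, and by symmetry $F\subseteq A$. Some member $Y_j$ is not contained in $B_1$. By Lemma~\ref{lem:count} it is free over $B_1$, so $Y_j\setminus F\subseteq B_2\setminus A$. Put $A_2=\gen{A\cup Y_j}$. Then $\delta(A_2)=\delta(A)-\Delta(A,Y_j)$. Since $A\leq B_2$, Corollary~\ref{cor:submod} gives $A_2=A\oplus_FY_j$ and $\delta(A_2)=\delta(A)$. Hence $A_2\leq B_2$. In the same way, a member not contained in $B_2$ gives $A_1\leq B_1$. The two members are isomorphic over $F$, so $A_1$ and $A_2$ are isomorphic over $A$.
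\end{proof}

\begin{cor}\label{cor:mu}
$\K_\mu$ is an amalgamation class satisfying \textup{(G2)} and \textup{(G3)}.
\end{cor}

\begin{proof}
If the free amalgam of $B_1$ and $B_2$ over $A$ is not in $\K_\mu$, identify $A_1$ with $A_2$ and use induction on $|B_1\setminus A|$. If $A\ll B_1$, then no such $A_1$ exists, which gives (G2). By Remark~\ref{rem:small}(1), a single flag belongs to $\K_0$ and contains no code, which gives (G3).
\end{proof}

Let $M_\mu$ be the countable $\K_\mu$-rich space, and let $T_\mu=\Th(M_\mu)$. To pass to other models of $T_\mu$, we need to know that obstructions to amalgamation have bounded size.

\begin{lemma}\label{lem:local}
Let $(F,Y)$ be a code.
\begin{enumerate}
\item Let $F$ be tight in $A\in\K_\mu$, and suppose that $D=A\oplus_FY$ contains a large bunch of type $(G,Z)$. Then either $|Z|<|Y\setminus F|$, or the bunch is over $F$ and has $Y$ as a member.
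\item There is $n<\omega$ such that, for every embedding of $F$ onto a tight subset of $M_\mu$, some tight set $A_0\supseteq F$ of size at most $n$ satisfies $A_0\oplus_FY\notin\K_\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma~\ref{lem:closed}(3), $A\leq D\in\K_0$. At most $|Y\setminus F|$ members have an element outside $A\cup G$. So if $G\not\subseteq A$, then Lemma~\ref{lem:few} gives $\mu(G,Z)<\mu_0(|G|)+|Y\setminus F|$, and hence $|Z|<|Y\setminus F|$.

Suppose $G\subseteq A$. Some member $Z'$ is not contained in $A$. As in the proof of Lemma~\ref{lem:muam}, the set $A\cup Z'$ is tight, equals $A\oplus_GZ'$, and has predimension $\delta(A)$. By Remark~\ref{rem:free}(2) and the definition of a code, $A\cup Z'=D$. By Remark~\ref{rem:base}, $G=\gen{\base(D/A)}=F$. So $Z'=Y$.

(2) There is a closed $A\supseteq F$ in $M_\mu$ with $A\oplus_FY\notin\K_\mu$. Otherwise, repeated use of richness would produce a large bunch over $F$ in a closed subset of $M_\mu$. By (1), the space $A\oplus_FY$ contains a large bunch whose union $W$ has size bounded in terms of $|Y|$. Then $A_0=\gen{F\cup(W\cap A)}$ has bounded size, and $A_0\oplus_FY$ contains the same bunch.
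\end{proof}

For a non-marker $x$, let $H(x)$ be the set of markers forming an $H$-pair with $x$.

\begin{lemma}\label{lem:markers}
There is $k<\omega$ such that every non-marker $x\in M_\mu$ satisfies $|H(x)|=k$ and $x\in\cl(H(x))$. Moreover, $H(x)\neq H(x')$ for distinct non-markers $x,x'$.
\end{lemma}

\begin{proof}
If $\{x,u\}$ is an $H$-pair, then it is tight in any space containing it, and $(\{x\},\{x,u\})$ is a code. Let $k=\mu_0(1)+7\theta+2$ be the value of $\mu$ on such codes, so that $|H(x)|\leq k$. Suppose $|H(x)|<k$, and take a closed $A\supseteq\{x\}\cup H(x)$. By Lemma~\ref{lem:local}(1), $A\oplus_{\{x\}}\{x,u\}\in\K_\mu$. Richness then gives an element of $H(x)$ outside $A$, a contradiction.

If $x\notin\cl(H(x))$, then Corollary~\ref{cor:rel} with $A=\cl(H(x))$ and $X=\{x\}$ gives $0\leq3\theta-k$. If $H(x)=H(x')$ with $x\neq x'$, then the same corollary with $A=\emptyset$ and $X=\{x,x'\}\cup H(x)$ gives $0\leq6\theta+k-2k$. Both inequalities are false.
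\end{proof}

\subsection{Strong minimality}

\begin{proposition}\label{prop:sat}
Every $\omega$-saturated model $M$ of $T_\mu$ is $\K_\mu$-rich. The set $U$ is strongly minimal, and every element of $M$ is definable over finitely many elements of $U$.
\end{proposition}

\begin{proof}
In $M_\mu$, every set of size $n$ lies in a tight set of size at most $4\theta n$, and every finite tight set belongs to $\K_\mu$. These statements are first-order, so they hold in $M$. The same is true of Lemma~\ref{lem:local}(2). As $\delta$ takes non-negative integer values on finite tight sets, every finite subset of $M$ lies in a closed set.

Call $A\leq B$ a \emph{zero extension} if $\delta(A)=\delta(B)$. Every zero extension is a finite chain of minimal proper ones. By Remarks~\ref{rem:free}(2) and~\ref{rem:base}, a minimal proper zero extension has the form $B=A\oplus_FY$, where $F=\gen{\base(B/A)}$ and $(F,Y)$ is a code. Let $A\leq M$.

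\emph{Step 1: every zero extension $B\in\K_\mu$ of $A$ embeds over $A$ onto a closed subset of $M$.} We may assume that $B=A\oplus_FY$ is minimal. Take $A_0\subseteq M$ as in Lemma~\ref{lem:local}(2), and let $A^+=\cl(A\cup A_0)$. Then $A^+\oplus_AB=A^+\oplus_FY$ contains $A_0\oplus_FY$ as a tight subset, so it is not in $\K_\mu$. By Lemma~\ref{lem:muam} and minimality, $B$ embeds over $A$ onto a closed subset of $A^+$.

\emph{Step 2: if $B\leq M$ is a zero extension of $A$, then $B\subseteq\acl(A)$.} Again we may assume that $B=A\oplus_FY$ is minimal. Distinct closed copies of $B$ over $A$ intersect in a closed set, which equals $A$ by minimality. So finitely many such copies give a bunch of type $(F,Y)$. Hence there are at most $\mu(F,Y)$ of them.

\emph{Step 3: markers.} Let $u\notin A$ be a marker. The set $A\cup\{u\}$ is tight, and $\delta(A\cup\{u\})\leq\delta(A)+1$. So by \eqref{eq:d}, either $\cl(Au)$ is a zero extension of $A$, or $A\cup\{u\}$ is closed and equals $A\oplus_\emptyset\{u\}$. The same dichotomy holds in $M_\mu$. By Step~2, the second case holds whenever $u\notin\acl(A)$. Every finite space consisting of markers is in $\K_\mu$, so $U$ is infinite. By saturation, $M$ contains a marker outside $\acl(A)$.

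\emph{Step 4: richness.} Let $A\leq B\in\K_\mu$, and view $B$ as a closed subset of $M_\mu$. By Lemma~\ref{lem:markers}, there are markers $u_1,\dots,u_n\in M_\mu$ with $B\subseteq\cl(u_1\dots u_n)$. Let $B_j=\cl(Au_1\dots u_j)$, computed in $M_\mu$. By Step~3, each $B_{j+1}$ is either a zero extension of $B_j$ or equals $B_j\oplus_\emptyset\{u_{j+1}\}$. Using Steps~1 and~3, we embed $B_1,\dots,B_n$ successively over $A$ onto closed subsets of $M$. Since $B\leq B_n$, this shows that $M$ is rich.

By Step~3 and Fact~\ref{fact:generic}, all markers outside $\acl(A)$ have the same type over $A$. This holds for every closed $A$ in every $\omega$-saturated model, so $U$ is strongly minimal. Finally, by Lemma~\ref{lem:markers}, each non-marker $x$ is definable over the $k$ elements of $H(x)$.
\end{proof}

Let $T_U$ be the theory of the structure induced on $U$ by the $\emptyset$-definable relations of $T_\mu$.

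\begin{theorem}\label{thm:sm}
The theory $T_\mu$ is almost strongly minimal, and it is neither CM-trivial nor equational. The theory $T_U$ is strongly minimal and not equational.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:sat}, $T_U$ is strongly minimal, $T_\mu$ is almost strongly minimal, and (G1) holds. Together with Corollary~\ref{cor:mu}, this lets us apply Propositions~\ref{prop:ample} and~\ref{prop:noneq} to $T_\mu$.

It remains to show that $T_U$ is not equational. Let $\varphi(\bar x,\bar y)$ say that $\bar x$ enumerates $H(p)$ and $\bar y$ enumerates $H(q)$, for some point $p$ and plane $q$ with $R_0(p,q)$. Suppose that in $T_U$ this formula is a Boolean combination of equations, with parameters in some closed set $B$. Relativized to $U$, these are also equations in $T_\mu$.

Let $s_0,s_1$ be the types over $B$ from Proposition~\ref{prop:noneq}. A \emph{lift} of $s_i$ is a type $\tp(\bar a,\bar b/B)$, where $\bar a$ and $\bar b$ enumerate $H(p)$ and $H(q)$ for some $(p,q)\models s_i$. Any two lifts of $s_i$ differ by permutations of the variables within $\bar x$ and within $\bar y$, so there are finitely many. By Lemma~\ref{lem:markers}, the lifts of $s_0$ contain $\varphi$ and the lifts of $s_1$ contain $\neg\varphi$.

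Fix $i$, and take the sequence $(p_n,q_n)_{n<\omega}$ given by Proposition~\ref{prop:noneq}. Choose enumerations $\bar a_n$ of $H(p_n)$ and $\bar b_n$ of $H(q_n)$. By Ramsey's theorem, we may assume that $(\bar a_n,\bar b_m)$ realizes the same lift $s$ of $s_i$ for all $n<m$, and that $(\bar a_n,\bar b_n)$ realizes the same lift $s'$ of $s_{1-i}$ for all $n$. Then every equation in $s$ belongs to $s'$. By permuting the enumerations uniformly, we can make $s$ any prescribed lift of $s_i$.

Among the finitely many lifts of $s_0$ and $s_1$, choose $s$ whose set of equations is maximal under inclusion. The corresponding $s'$ contains exactly the same equations as $s$. But $s$ and $s'$ disagree on $\varphi$, a contradiction.
\end{proof}

\begin{cor}\label{cor:onevar}
There is a non-equational theory in which every formula $\varphi(x,y)$ with $x$ a single variable is a Boolean combination of equations.
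\end{cor}

\begin{proof}
Take $T_U$. By strong minimality there is $n$ such that every instance $\varphi(x,b)$ either has at most $n$ solutions or at most $n$ non-solutions. Let $\chi(y)$ define the first case. Then $\varphi$ is a Boolean combination of $\chi$, $\varphi\wedge\chi$ and $\neg\varphi\wedge\neg\chi$. The first of these does not involve $x$, and the other two have only finite instances. So all three are equations.
\end{proof}

\end{document}
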